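\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newtheorem{fact}{Fact}
\newcommand{\bct}{\ensuremath{\operatorname{BC}(T)}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\head}{\mathsf{head}}
\DeclareMathOperator{\core}{\mathsf{core}}
\DeclareMathOperator{\guard}{\mathsf{guard}}
\DeclareMathOperator{\absb}{\mathsf{abs}}

\begin{document}
\title{Branch-and-Cut with Learning\\ Is Not Polynomially Bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that branch-and-cut with conflict learning needs superpolynomially many steps on an explicit family of infeasible $\{0,1\}$ programs. The solver may branch on arbitrary splits, use coefficients of any magnitude, and learn and reuse disjunctions of any number of linear inequalities. In the terms of proof complexity, Kraj\'{\i}\v{c}ek's dag-like system Res(CP) is not polynomially bounded on CNF formulas. The question has been open since 1998. The proof has two main parts. After a random restriction, membership in a polytope with polynomially many facets can be tested with few linear equations. Programs that remember few equations can then be simulated by rectangle dags, however large their coefficients are.
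\end{abstract}

\section{Introduction}

The goal of this paper is to establish an unconditional limit on solvers whose core is integer linear programming. Manolios and Papavasileiou~\cite{imt} proposed ILP Modulo Theories and the \bct{} architecture, in which branch-and-cut replaces the SAT core of an SMT solver. The limits of a SAT core are understood through lower bounds for resolution. We ask for the corresponding limits of an ILP core.

A solver that branches, cuts, and learns from conflicts~\cite{achterberg} derives disjunctions of linear inequalities and reuses them. The matching proof system is Res(CP), introduced as R(CP) by Kraj\'{\i}\v{c}ek~\cite{kra98}. Proving lower bounds for it is a central problem of proof complexity~\cite[Section~22.2]{kra19}. In December 2026, Hirsch and Sluch~\cite{hs} reported that no superpolynomial bound for CNF formulas was known, even with coefficients written in unary.

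We prove such a bound with no restriction on the coefficients, the number of inequalities in a line, or the depth. The instances are Tseitin formulas in which each variable is replaced by a table lookup. We convert a short refutation into a small dag-like communication protocol, which a known lifting theorem rules out. One player, Bob, receives a small random sample of the table entries. The other, Alice, receives the pointers and all remaining entries. Her entries do not affect the truth of the formula, so she may choose them at random and change them as the protocol runs. The randomness lets us handle lines with many inequalities. The freedom to change them lets us handle large coefficients.

Section~\ref{sec:model} defines the model and states the result. Section~\ref{sec:restrict} describes the random restriction. Sections~\ref{sec:test} and~\ref{sec:coeff} treat wide lines and large coefficients, and Section~\ref{sec:proof} completes the proof. Related work is discussed in Section~\ref{sec:related}, and open problems in Section~\ref{sec:concl}.

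\section{Branch-and-Cut with Learning}\label{sec:model}

The side conditions of \bct{} are semantic, so an infeasible instance can be dropped in one transition. To measure the work of a solver, we require every step to be justified locally.

\subsection{Formal Preliminaries}

Variables range over $\{0,1\}$, and entailment refers to $\{0,1\}$ points. A \emph{constraint} is an integer linear inequality. A \emph{subproblem} is a finite set of constraints. Clauses are viewed as constraints in the usual way. Logarithms are binary, and we omit immaterial roundings.

\begin{definition}[Refutation]
A refutation of a set $F$ of constraints is a sequence of subproblems that ends with $\emptyset$, in which every member $C$ is justified by one of two rules.
\begin{description}
\item[\texttt{Drop}] At most two constraints of $C$, together with at most one constraint of $F$, have no common solution.
\item[\texttt{Branch}] There are earlier members $C'$ and $C''$, possibly equal, such that for all $c'\in C'$ and $c''\in C''$, some set of at most two constraints of $C$ entails $c'\vee c''$.
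\end{description}
Its size is the number of subproblems plus the number of distinct constraints.
\end{definition}

\begin{example}
Branching on a split is \texttt{Branch} with $C'=C\cup\{f\le k\}$ and $C''=C\cup\{f\ge k+1\}$. Adding a rounded linear combination $c$ of two constraints is the case $C'=C''=C\cup\{c\}$. Forgetting constraints, or closing a node by a learned conflict, is the case $C'=C''\subseteq C$. Farkas certificates and split cuts take polynomially many such steps.

A line of Res(CP) is a disjunction of constraints. Replace each line by the set of the negations of its disjuncts. Input lines, bounds, and split axioms then follow by \texttt{Drop}. Addition, rounding, cut, weakening, and deletion of a false disjunct are instances of \texttt{Branch}.
\end{example}

A \emph{rectangle dag} for a search problem on $\mathcal A\times\mathcal Y$ is a dag of out-degree at most two whose nodes are rectangles. The root is $\mathcal A\times\mathcal Y$, each inner node is covered by its children, and each leaf has an answer valid on all of it. For a CNF formula in variables $z_e$, the \emph{$m$-lifted search problem} gives Alice pointers $a_e\in[m]$ and Bob tables $y_e\in\{0,1\}^m$. It asks for a clause falsified by $z_e=y_{e,a_e}$.

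The \emph{Tseitin formula} of a graph has a variable for each edge. It prescribes the parity of the edges at each vertex, and the prescribed parities have odd sum. We use three known results.

\begin{fact}[\cite{muroga}]\label{f:weights}
Every constraint in $r$ variables is equivalent to one whose coefficients have absolute value $2^{O(r\log r)}$.
\end{fact}

\begin{fact}[\cite{bsw}]\label{f:width}
Suppose that in a connected graph every set containing between a third and two thirds of the vertices has at least $k$ boundary edges. Then its Tseitin formula needs resolution width at least $k$.
\end{fact}

\begin{fact}[\cite{ggks}]\label{f:lift}
There is a constant $c_0$ with the following property. If a CNF formula with $r$ variables and clauses of bounded length needs resolution width $k$, and $m\ge r^{c_0}$, then every rectangle dag for its $m$-lifted search problem has size $2^{\Omega(k)}$.
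\end{fact}

\subsection{The Instances}

Fix an explicit family of graphs $G_n$ on $n=4^i$ vertices, with degrees at most a constant $d$, such that $|\partial U|\ge|U|$ whenever $|U|\le n/2$. Parallel edges are allowed. Let $M=n^\kappa$, where $\kappa$ is a large integer constant.

The formula $F_n$ has, for each edge $e$, a \emph{table} of $M$ bits and a pointer $a_e$ of $\log M$ bits. Let $z_e$ denote the table bit selected by $a_e$; it is not a variable. For each vertex, each choice of pointers for its edges, and each assignment of the wrong parity to the selected bits, one clause excludes that combination. Thus $F_n$ says that $z$ satisfies the Tseitin formula of $G_n$. It is unsatisfiable and has size $n^{O(1)}$.

\begin{theorem}\label{t:main}
Every refutation of $F_n$ has size $n^{\omega(1)}$.
\end{theorem}

In particular, Res(CP) with binary coefficients is not polynomially bounded. Neither are Res(LP) and min-plus PCR, which are equivalent to it on CNF formulas~\cite[Theorem~4.4]{hs}. The bound applies equally when a theory solver supplies the clauses of $F_n$ lazily.

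\section{Restricting the Instance}\label{sec:restrict}

Let $N$ be the total number of table bits, and let $m=(dn)^{c_0}$. Bob will receive a set $B$ of positions, $4m$ from each table. We choose $\kappa\ge100$ so that $b=|B|\le N^{0.01}$, and put $\varepsilon=1/(100\kappa)$. An assignment to the tables is written $p=(x,y)$, where $y$ is the part in $B$. We call $x$ a \emph{row}.

From now on we fix a constant $A\ge1$ and assume that $F_n$ has a refutation of size at most $N^A$, with $n$ sufficiently large. Hidden constants may depend on $A$. By Fact~\ref{f:weights}, the $j$-th constraint can be written as $s_j>0$, where
\[
s_j=Z_j(p)+o_j(a),\qquad o_j(a)\in\mathbb Z+\tfrac12,
\]
and $Z_j$ is an integer linear form with coefficients of absolute value at most $2^{N^2}$.

\subsection{Choosing Bob's Positions}

We identify two kinds of exceptional positions and choose $B$ to contain few of them. For a list of forms, the \emph{column} $c_i$ is the vector of their coefficients at position $i$.

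For an affine function $u$ of $p$, let $\|u\|$ be the $\sqrt N$-th largest of the absolute values $|u_i|$ of its coefficients. This quantity is homogeneous and continuous, although it is not a norm. Given a list $\tau$ of $r$ constraints, repeat the following $\sqrt N$ times: from the remaining columns, remove a basis of their span that has maximum volume. Let $\head(\tau)$ be the set of removed positions. By Cramer's rule, any other column is a combination of each basis with coefficients in $[-1,1]$. Therefore
\begin{equation}\label{e:head}
|u_i|\le r\|u\|\qquad\text{for $i\notin\head(\tau)$ and $u$ in the span of the $s_j$, $j\in\tau$.}
\end{equation}

For $0\le\lambda\le N^2+1$, obtain $Z_j^{(\lambda)}$ by dividing the coefficients of $Z_j$ by $2^\lambda$ and rounding toward zero. These forms and the single table bits are the \emph{digit forms}. There are at most $N^{A+3}$ of them. The \emph{dimension} of a form is the largest size of a set of positions whose coefficients have distinct subset sums. Every coefficient is a $\{0,\pm1\}$-combination of those in a largest such set. So a form of dimension $k$ takes at most $(2N+1)^k$ values, and it takes each with probability at most $2^{-k}$.

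Let $\mathbf Z$ be a list of $r\le N^{0.001}$ digit forms of dimension at most $4b$. For a set $S$ of positions, the sum $U_S=\sum_{i\in S}p_ic_i$ with uniform $p$ has entropy at most $N^{0.012}$. We build $N^{0.02}$ disjoint sets, called \emph{absorbers}, one after another. Each starts empty, and we add an unused position to it as long as some such position raises the entropy of $U_S$ by more than $1/(200b^2)$. Their union $\absb(\mathbf Z)$ has at most $N^{0.06}$ elements. The entropy added by position $i$ is the Jensen--Shannon divergence of $U_S$ and $U_S+c_i$. Pinsker's inequality gives
\begin{equation}\label{e:abs}
d_{\mathrm{TV}}(U_S,\,U_S+c_i)\le\frac1{10b}\qquad\text{for every absorber $S$ and $i\notin\absb(\mathbf Z)$.}
\end{equation}

\begin{lemma}\label{l:positions}
Let $w=10A$. We can choose $B$, and a partition of all positions into any given constant number of blocks, so that the following hold for $1\le r\le N^{0.001}$.
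\begin{enumerate}
\item[(a)] Every list $\tau$ of $r$ constraints has a set $\core(\tau)\subseteq B$ of size at most $wr$ such that, for every constraint $j$, the set $\guard(\tau,j)=(B\cap\head(\tau,j))\setminus\core(\tau)$ has size at most $w$.
\item[(b)] $|B\cap\absb(\mathbf Z)|\le wr$ for every list $\mathbf Z$ of $r$ forms as above.
\item[(c)] For every $u$ in the span of $r$ of the $s_j$, every block has at least $N^{0.495}$ positions $i\notin B$ with $|u_i|\ge\|u\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $B$ uniformly. A fixed set of at most $N^{0.51}$ positions has $wr$ elements in $B$ with probability at most $(N^{0.51}b/N)^{wr}\le N^{-4.8Ar}$. A union bound gives (b). It also gives $|B\cap\bigcup_{l\le r}\head(\tau,j_l)|\le wr$ for all $\tau$ and $j_1,\dots,j_r$. For (a), start with an empty core, and add $B\cap\head(\tau,j)$ whenever this contributes more than $w$ new elements. This happens fewer than $r$ times.

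For (c), assign positions to blocks at random. For a fixed list, the sets $\{i:|u_i|\ge1\}$ are determined by an arrangement of $2N$ hyperplanes in $\mathbb R^r$, so there are $N^{O(r)}$ of them. A set of at least $\sqrt N$ positions meets every block in $\Omega(\sqrt N)$ positions, except with probability $e^{-\Omega(\sqrt N)}$. Take a union bound and discard the $b$ positions of $B$. \qed
\end{proof}

\subsection{Fixing Bits}

Choose each pointer $a_e$ uniformly among Bob's positions in table $e$. Choose a uniform vertex $v^*$ and a uniform edge assignment $z^*$ among those that violate exactly $v^*$. Put each edge in a set $\Phi$ independently with probability $1/(100d)$. The restriction $\rho$ sets the selected position of each $e\in\Phi$ to $z^*_e$. It also sets each unselected position of $B$, independently with probability $1/2$, to a uniform bit. We call $y$ \emph{admissible} if it extends $\rho$.

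Fix $a$, $v^*$, and a constant $\bar w$. A \emph{term} is an assignment to at most $\bar w$ positions of $B$. An edge is \emph{remote} if its distance from $v^*$ exceeds $\bar w$. A term is \emph{dead} if its values on the selected positions of remote edges have probability zero under $z^*$. Otherwise it is \emph{live}. The next lemma adapts the switching lemma of Segerlind, Buss and Impagliazzo~\cite{sbi}.

\begin{lemma}\label{l:terms}
(a) For every dead term there are at most $\bar w$ vertices, one of which is violated whenever $y$ satisfies the term.

(b) Let $\Gamma$ be a family of live terms and $t\ge1$. With probability at least $1-2^{-t}$ over $\rho$, there is a decision tree of depth $O(t)$ with the following property. If an admissible $y$ satisfies no term of $\Gamma$, then the bits read on $y$ contradict every term of $\Gamma$.
\end{lemma}
\begin{proof}
The assignment $z^*$ is uniform on an affine space whose equations are the parities of cuts. So a dead term gives the wrong parity to a cut $\partial U$ of remote edges. We may take $U$ connected with $|U|\le n/2$. Then $|U|\le\bar w$ and $v^*\notin U$, which proves (a).

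For (b), first read the $O(1)$ selected positions of the edges that are not remote. It remains to treat live terms without such positions. Call two terms \emph{separated} if they share no position and the edges of their selected positions are at distance greater than $4\bar w+2$.

The restrictions of $z^*$ to the edges of pairwise separated terms are independent. Otherwise some connected $U$ with $|U|\le n/2$ has its boundary within these edges, and the boundary meets $k\ge2$ of the terms. Then $U$ contains $k$ disjoint connected sets of more than $2\bar w$ vertices each, whereas $|\partial U|\le k\bar w$. This contradicts expansion. It follows that $\rho$ satisfies pairwise separated live terms independently, each with probability $\Omega(1)$.

We induct on the maximum size of a term. The claim is trivial if the family is empty or contains the empty term. If it has $ct$ pairwise separated terms, for a large constant $c$, then $\rho$ satisfies one with probability at least $1-2^{-t}$, and the claim is vacuous. Otherwise a maximal separated subfamily yields $t'=O(t)$ positions that meet every term. Read them. For each of the $2^{t'}$ answers, the uncontradicted terms become shorter and remain live. Apply the induction hypothesis with $t+t'$ to each answer. \qed
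\end{proof}

\section{Testing Subproblems with Few Equations}\label{sec:test}

Throughout this section $a$ and $v^*$ are fixed. We show that, for most rows, a subproblem can be tested by examining $O(N^\varepsilon)$ of its constraints.

\subsection{Inferring Constraints}

Suppose that we have nonzero estimates $\sigma_k$ of the values $s_k(p)$. For a list $\tau$ and a constraint $j$, put
\begin{equation}\label{e:delta}
\delta_j(\tau)=\min_\alpha\Big(\frac1N\sum_{k\in\tau}|\alpha_k\sigma_k|+\Big\|s_j-\sum_{k\in\tau}\alpha_ks_k\Big\|\Big).
\end{equation}
We say that $\tau$ \emph{settles} $j$ if $|\sigma_j|>N^{0.02}\delta_j(\tau)$. A list settles its own members, and enlarging a list preserves what it settles. A list is \emph{critical} at $x$ if there are $y$ and nonzero numbers $\sigma_k$ with $|s_k(x,y)|\le2|\sigma_k|$ such that no entry is settled by the others.

\begin{lemma}\label{l:critical}
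Fix a list $\tau$ of $r$ constraints, $2\le r\le N^{0.001}$, and fix $x$ outside one block. If the rest of $x$ is uniform, then $\tau$ is critical with probability at most $N^{-r/5}$.
\end{lemma}
\begin{proof}
Write $s=(s_k)_{k\in\tau}$, and suppose that $\tau$ is critical with witness $y$. Given $\theta\ne0$, choose $k$ to maximize $|\theta_k\sigma_k|$. Since $k$ is not settled by the others,
\[
|\theta_k\sigma_k|\le N^{0.02}\big(r|\theta_k\sigma_k|/N+\|\theta\cdot s\|\big).
\]
Hence $\|\theta\cdot s\|>0$ and $|\theta\cdot s(x,y)|\le4rN^{0.02}\|\theta\cdot s\|$. Let $y'$ agree with $y$ on $B\cap\head(\tau)$ and be zero elsewhere. There are at most $2^{wr}$ choices for $y'$. By~\eqref{e:head}, $s(x,y')$ lies in
\[
\mathcal K=\{\xi\in\mathbb R^r:\ |\theta\cdot\xi|\le N^{0.03}\|\theta\cdot s\|\text{ for all }\theta\}.
\]
This is a symmetric convex body that does not depend on $x$. By John's theorem, after a linear change of coordinates it contains the unit ball and lies in the ball of radius $\sqrt r$. Then $\|\theta\cdot s\|\ge N^{-0.03}$ for every unit vector $\theta$.

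Put $t=N^{0.49}$. Using Lemma~\ref{l:positions}(c), greedily choose $t$ disjoint sequences of $r$ columns in the block and outside $B$, so that each column is at distance at least $N^{-0.03}$ from the span of its predecessors in the sequence. Fix all other bits, and let $X=\sum x_ic_i$ over the chosen columns. For any $\xi$ and a standard Gaussian vector $\theta$,
\[
\Pr[\,|X-\xi|\le\sqrt r\,]\le e^{r/2}\,\E\,e^{-|X-\xi|^2/2}\le e^{r/2}\,\E_\theta\prod_i|\cos(\theta\cdot c_i/2)|.
\]
By H\"older's inequality, the last expectation is at most the maximum, over the $t$ sequences, of $\E_\theta\prod_c|\cos(\theta\cdot c/2)|^t$. Conditioned on its predecessors, $\theta\cdot c$ is Gaussian with deviation at least $N^{-0.03}$, so its density modulo $2\pi$ is $O(N^{0.03})$. Each factor therefore contributes $O(N^{0.03}/\sqrt t)=O(N^{-0.215})$. Sum over $y'$. \qed
\end{proof}

\subsection{Covering the Remaining Constraints}

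Lemma~\ref{l:critical} needs a list that is independent of one block. The constraints that remain after a round of inference depend on all of $x$. The next lemma replaces them by slightly larger sets that again ignore a block.

\begin{lemma}\label{l:cover}
Let $T$ be a constant, $0<\beta<10^{-4}$, and $K\ge1$. Let $x=(x_1,\dots,x_{2^T})$ be drawn from a finite product space. For $j\in\cL$ let $V_j=\{x:\sum_if_{j,i}(x_i)\le0\}$, where the $f_{j,i}$ are real functions and $|\cL|(32\sqrt\beta)^T<1$. Put $V(x)=\{j:x\in V_j\}$.

There is a family of $2^{O((K/\beta)^4)}$ maps from points to subsets of $\cL$, each ignoring some coordinate, with the following property. With probability at least $1-2^{-K}$, the set $V(x)$ is covered by at most $2^T$ of their values at $x$, each of size at most $20|V(x)|/\beta$.
\end{lemma}
\begin{proof}
We describe a randomized recursive procedure. A call has a pool $P\subseteq\cL$ and a set of free coordinates, which are conditioned to lie in a product set. The other coordinates are fixed. The call must cover $V(x)\cap P$, and returns at once if $P$ is empty. Initially $P=\cL$ and all coordinates are free.

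For each $j\in P$ and free $i$, order the current values of $x_i$ by $f_{j,i}$. Split them into $O(1/\beta)$ intervals, so that each interval has mass at most $\beta2^{-T}$ or has $f_{j,i}$ constant on it. Rounding $f_{j,i}$ up, or down, within its interval gives sets $V_j^-\subseteq V_j\subseteq V_j^+$. Changing one coordinate at a time shows that their masses satisfy $\pi_j^+\le\pi_j^-+\beta$.

Split the free coordinates into two equal halves. A half \emph{flags} $j$ if a fresh sample of that half has a rounded-down sum no larger than the actual one with probability at most $\sqrt{\pi_j^+}$. Each half flags $j$ with probability at most $\sqrt{\pi_j^+}$. If $x\in V_j$, then some half flags $j$, because the product of the two probabilities is at most $\pi_j^+$.

Put $t=\lceil2(K+T+3)/\beta\rceil$. An iteration samples $t^2$ members of $P$ and reveals the intervals containing the free coordinates for each of them. This shrinks the product set. Success is determined by the revealed intervals, as follows.
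\begin{itemize}
\item Suppose that the average of $\pi_j^-$ over $P$ is at least $\beta$. The iteration succeeds if $x\in V_j^-$ for at least a $\beta/2$ fraction of the sample. This has probability at least $\beta/2$. The call then outputs $P$. The success is \emph{misleading} if $|V(x)\cap P|<\beta|P|/20$.
\item Otherwise the expected flagged fraction is at most $3\sqrt\beta$. The iteration succeeds if at most an $8\sqrt\beta$ fraction of the sample is flagged. This has probability at least $1/2$. For each half, we then make a call with that half fixed, the other half free, and the members of $P$ flagged by the fixed half as the pool. The success is \emph{misleading} if more than $32\sqrt\beta|P|$ members are flagged.
\end{itemize}
After a failure we iterate in the smaller product set, at most $t$ times in all.

A call has no success with probability at most $2^{-K-T-3}$. By Chernoff bounds, an iteration has a misleading success with probability at most $2^{-\beta t^2/2}$. So with probability at least $1-2^{-K}$ neither event occurs in any call. In that case all pools at depth $T$ are empty, and the outputs are as required. Fix the sampling coins so that this probability is preserved. An output is determined by the coordinates that are fixed in its call and by the path and intervals leading to that call. The latter take $O(t^3\log(1/\beta))$ bits, and each such string defines one map. \qed
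\end{proof}

\subsection{The Test}

A test knows $x$ and makes two kinds of queries. It may read a bit of $y$, or it may \emph{estimate} $s_j$. An estimate reveals $Z_j^{(\lambda)}(p)$ for $\lambda=N^2+1,N^2,\dots$ and stops as soon as $\lambda=0$ or
\[
\sigma_j=2^\lambda Z_j^{(\lambda)}(p)+o_j(a)\quad\text{satisfies}\quad|\sigma_j|\ge2^\lambda N^2.
\]
Its answer is the last equation revealed, which implies $|s_j(p)-\sigma_j|\le|\sigma_j|/N$. The first form is zero, and $Z_j^{(\lambda)}-2Z_j^{(\lambda+1)}$ has coefficients in $\{0,\pm1\}$. Hence only $O(N^4)$ different equations can occur while $s_j$ is estimated.

\begin{theorem}\label{t:test}
For a suitable constant $\bar w$ and a suitable constant number of blocks, the following holds with probability $1-o(1)$ over $x$ and $\rho$. Every subproblem $C$ of the refutation has a test that makes $O(N^\varepsilon)$ queries and ends in one of two ways.
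\begin{enumerate}
\item[(i)] It names a constraint of $C$ that is violated.
\item[(ii)] It accepts, and lists for each $j\in C$ a set of $O(1)$ dead terms, one of which is satisfied if $j$ is violated.
\end{enumerate}
The conclusion holds for every admissible $y$ that satisfies the answers.
\end{theorem}
\begin{proof}
Put $R=\lceil2A/\varepsilon\rceil+1$ and $\bar w=wR$. Define $K_0,\dots,K_R$ by $K_R=N^{\varepsilon/4}$ and $K_{t+1}=K_t^{30}$. Let $\beta=1/K_0$, take a constant $T$ with $N^{A+1}(32\sqrt\beta)^T<1$, and use $2^{TR}$ blocks.

\emph{Pools.} A pool of round $t$ is a set of at most $N^{A-t\varepsilon/2}$ pairs $(j,\gamma)$, where $\gamma$ is a term of size at most $wt$. Pools of round $R$ are empty. We construct families $\cF_t$ of at most $2^{K_t/2}$ maps from rows to pools of round $t$, each ignoring $2^{T(R-t)}$ blocks. They will not depend on $\rho$. The family $\cF_0$ consists of the constant maps $\{(j,\emptyset):j\in C\}$.

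Fix $\cP\in\cF_t$ and write $K=K_t$. An \emph{outcome} $\omega$ consists of a nonempty list $\tau$ of at most $K^3$ constraints, answers to their estimates, and values for at most $K^5$ bits of $y$, including $\core(\tau)$. There are at most $2^{K^6}$ outcomes. An \emph{extension} of $(j,\gamma)$ is a pair $(j,\gamma')$ in which $\gamma$ has been extended to $\guard(\tau,j)$.

Let $\alpha$ attain the minimum in~\eqref{e:delta}, and put $u=s_j-\sum\alpha_ks_k$. Define
\[
f_{j,\gamma'}(x)=\sum_{k\in\tau}\alpha_k\sigma_k+u(x,y^\circ),
\]
where $y^\circ$ follows $\omega$ on the core, follows $\gamma'$ on the guard, and is zero elsewhere. If $y$ satisfies the answers for $\tau$, the core values, and $\gamma'$, then~\eqref{e:head} gives
\begin{equation}\label{e:approx}
|s_j(x,y)-f_{j,\gamma'}(x)|\le N^{0.012}\delta_j(\tau).
\end{equation}
Call the extension \emph{unsafe} if $f_{j,\gamma'}(x)\le N^{0.012}\delta_j(\tau)$. This condition defines a halfspace in $x$.

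Let $\cL_\omega$ be the set of extensions of members of $\cP(x)$ whose terms are live and not contradicted by $\omega$. Let $V_\omega(x)$ be the set of its unsafe members. Divide the blocks ignored by $\cP$ into $2^T$ equal groups. For each $\omega$ and each fixing of the other blocks, apply Lemma~\ref{l:cover} to $\cL_\omega$, with these groups as coordinates and with $2K^6$ in place of $K$. Number the resulting maps, recording the ignored group in the number, and join maps with the same number across all fixings. Replace values that are too large for round $t+1$ by $\emptyset$. Over all $\cP$ and $\omega$ this gives $2^{O(K^{28})}$ maps, which form $\cF_{t+1}$.

\emph{Good events.} For each $\cP\in\cF_t$ we require three events, each of which fails with probability at most $2^{-K}$. The total failure probability is then $o(1)$.

First, the covers of Lemma~\ref{l:cover} exist for all $\omega$.

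Second, at most an $N^{-K/10}$ fraction of the $K$-tuples from $\cP(x)$ are critical at $x$. This follows from Lemma~\ref{l:critical} and Markov's inequality. If $\cP(x)\neq\emptyset$, then a random list of $N^\varepsilon$ of its members has both of the following properties with positive probability.
\begin{itemize}
\item No $K$ of its entries form a critical list.
\item For every $\omega$, if at least a $2K^6N^{-\varepsilon}$ fraction of $\cP(x)$ has an extension in $V_\omega(x)$, then so does some entry.
\end{itemize}
Fix such a list, independently of $\rho$, and call it the \emph{net}.

Third, for every $\tau$, all answers for it, and all core values, the tree of Lemma~\ref{l:terms}(b) exists, with depth $O(K^4)$, for the terms of the live unsafe extensions of the net. There are at most $2^{K^4}$ such choices, so we apply that lemma with parameter $2K^4$.

\emph{The test.} We maintain $O(1)$ current pools and the following invariant. If $j\in C$ is violated, then $y$ satisfies either a dead term recorded for $j$, or a term $\gamma$ with $(j,\gamma)$ in a current pool. In round $t$ we process each nonempty pool as follows. We may assume that some admissible $y$ satisfies the answers.

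Estimate all constraints in the net. If some $\sigma_j$ is negative, name $j$ and stop. Otherwise, among any $K$ entries of the net, one is settled by the other $K-1$. By averaging, any sublist with at least $K$ entries has $K-1$ entries that settle a $1/K$ fraction of it. Repeating this on the unsettled entries gives a list $\tau$ of at most $K^3$ constraints that settles the whole net.

Read $\core(\tau)$. For $j$ in the net we have $s_j(p)\ge\sigma_j/2>2N^{0.012}\delta_j(\tau)$. By~\eqref{e:approx}, $y$ satisfies no unsafe extension of a net member. Run the decision tree. Its answers contradict all live unsafe extensions of the net, and they complete an outcome $\omega$. By the choice of the net,
\[
|V_\omega(x)|\le2^{w+1}K^6N^{-\varepsilon}|\cP(x)|.
\]
Hence $V_\omega(x)$ is covered by at most $2^T$ values of maps in $\cF_{t+1}$, each of size at most $N^{-\varepsilon/2}|\cP(x)|$. These replace the pool. We also record the dead terms of all extensions.

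If $j$ is violated and $y$ satisfies $\gamma$ for some $(j,\gamma)$ in the pool, then by~\eqref{e:approx} the extension satisfied by $y$ is unsafe. It is dead or belongs to $V_\omega(x)$, so the invariant is preserved. Each constraint occurs in at most $2^{wt}$ pairs of a pool, so $O(1)$ terms are recorded for it. After $R$ rounds all pools are empty, and we accept. \qed
\end{proof}

\section{Eliminating Large Coefficients}\label{sec:coeff}

The tests use few equations, but Bob cannot afford to send his side of an equation with large coefficients. We show that Alice can keep changing her row so that such equations are never reached.

\subsection{Equation Programs}

Put $\ell=N^{2\varepsilon}$.

\begin{definition}[Equation Program]
An equation program for $a$ and $\rho$ has at most $2^\ell$ states. A state $q$ has at most $\ell$ equations, each giving the value of a digit form, a set $X_q$ of rows, and a rank in $\{0,\dots,2^\ell\}$. The start state has no equations, rank $2^\ell$, and at least half of all rows. For each $q$ and $x\in X_q$, one of the following holds, where $y$ ranges over the admissible inputs such that $(x,y)$ satisfies $q$.
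\begin{description}
\item[\texttt{Stop}] There are $O(1)$ vertices such that every $y$ violates one of them.
\item[\texttt{Step}] There is a digit form $Z'=2Z+Z''$, where $Z$ is zero or occurs in $q$, and $Z''$ has coefficients in $\{0,\pm1\}$. Each value of $Z'(x,y)$ determines a successor $q'$ of smaller rank with $x\in X_{q'}$. The equations of $q'$ are among those of $q$ and the new one.
\end{description}
\end{definition}

\begin{lemma}\label{l:program}
If the tests of Theorem~\ref{t:test} exist for at least half of the rows, then an equation program exists.
\end{lemma}
\begin{proof}
Walk backwards through the refutation from $\emptyset$, keeping an accepting transcript for the current subproblem $C$. If $C$ follows from $C'$ and $C''$, test both. If one accepts, move there and forget the other transcripts. If both name violated constraints, then one of at most two known constraints of $C$ is violated. So one of $O(1)$ dead terms holds, and Lemma~\ref{l:terms}(a) allows us to stop. If $C$ follows by \texttt{Drop}, then either the same applies, or a known clause of $F_n$ is false and its vertex is violated.

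A state consists of $C$ and the current transcripts. An estimate in progress keeps only its latest equation. The set $X_q$ consists of the rows whose tests follow these transcripts. There are $2^{O(N^\varepsilon\log N)}$ states. Rank them by the position of $C$, then by the progress of the tests, and then by $\lambda$. Moves that only forget use $Z'=0$. \qed
\end{proof}

\subsection{Clean Rows}

Fix an equation program. We use the parameters
\begin{gather*}
h=2\ell+27,\qquad k=3\ell(h+1)+30,\qquad L=\ell^5,\\
\Lambda=(8h+6)L,\qquad W=2(h+2)\Lambda,\qquad D=(\ell+13)W=O(\ell^8).
\end{gather*}
An equation of dimension greater than $4b$ is satisfiable by some $y$ for at most a $2^{b}2^{-3b}$ fraction of the rows. Discard the states that have such an equation, together with the $o(1)$ fraction of rows that can satisfy them. Call a state \emph{small} if all its forms have dimension at most $D+L$.

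Below, a \emph{list} has at most $h(k+1)+2$ states. A list contains $O(\ell^4)$ forms, and there are $2^{O(\ell^4)}$ lists. For a list $E$, let $E(p)$ be the vector of the values of its forms. For a row $x$ and a uniform row $x'$, put
\[
H(E)=H_x(E)=-\log\Pr[E(x',0)=E(x,0)].
\]
Define $H(E\mid F)=H(E,F)-H(F)$ and $I(E;F\mid G)=H(E\mid G)-H(E\mid F,G)$. These pointwise quantities obey the chain rule, and $H(E\mid F)\ge0$. Let $\mu$ be the uniform measure on all $p$. For a measure $\nu$ and a given $p$, let $\nu[E]$ be the mass of $\{p':E(p')=E(p)\}$, and put $\mu[E\mid F]=\mu[E,F]/\mu[F]$.

Each small state $v$ will have a threshold $t_v\in[W,(\ell+11)W]$. Alice will remember the values of $v$ once the states she keeps carry $t_v$ bits of information about them.

\begin{definition}[Stack]
A stack is a list $E=(q_1,\dots,q_j)$ of small states with $j\le h$. Let $E_i$ be its prefix of length $i$. Given a row $x$, let $\phi(v)$ be the least $i$ with $I(v;E_i)\ge t_v$, or $\infty$ if there is none, and put $J_i=\{v:\phi(v)\le i\}$. The stack is legal for $x$ if $x\in X_{q_j}$ and every small $v$ satisfies
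\begin{align}
I(v;E_i)&\le t_v+W&&\text{for all }i\le j,\label{e:legal1}\\
I(v;E_{\phi(v)})&\le t_v+W/2+(h+1-\phi(v))\Lambda&&\text{if }\phi(v)\le j.\label{e:legal2}
\end{align}
A class is the set of rows for which a given $E$ is legal with given $J_1,\dots,J_j$, where $|J_j|\le hk$, and on which $E$ and $J_{j-1}$ take given values.
\end{definition}

\begin{lemma}\label{l:clean}
There are thresholds and a set of \emph{clean} rows, containing more than half of all rows, such that the following hold for every clean $x$.
\begin{enumerate}
\item[(a)] $|H(E)+\log\mu[E]|\le L$ at $p=(x,y)$, for every list $E$ and every $y$.
\item[(b)] $I(E;F\mid G)\ge-L$ for all lists.
\item[(c)] $H(q'\mid q)\le L$ whenever $q'$ is a successor of $q$.
\item[(d)] If a stack is legal for $x$, then $|J_j|\le hk$.
\item[(e)] In each class containing $x$, the clean rows have measure at least $2^{-L-H(E,J_{j-1})}$.
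\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $P$ be the distribution of $E(x,0)$, and let $B'=B\cap\absb(E)$. Then $|B'|=O(\ell^4)$. The number $g$ of absorbers that avoid $B$ is at least $N^{0.02}/2$. Let $\eta$ be a $\{0,\pm1\}$-combination of the columns in $B\setminus B'$. Call an absorber \emph{good} if adding $\eta$ to its actual value gives a value that is at least half as likely. By~\eqref{e:abs}, the $g$ absorbers are good independently, each with probability at least $4/5$. Convolving with the other bits gives
\[
\Pr[E(x,0)=\zeta\text{ and some absorber is good}]\le2gP(\zeta+\eta).
\]
Call $\zeta$ \emph{$\eta$-bad} if $P(\zeta)>4gP(\zeta+\eta)$. At least half the mass of such a value has no good absorber, so the $\eta$-bad values have total mass at most $2\cdot5^{-g}$.

Let $\eta'$ be a $\{0,\pm1\}$-combination of the columns in $B'$. Suppose that $P(\zeta+\eta'+\eta)>2^LP(\zeta)$. Then either $\zeta+\eta'+\eta$ is $(-\eta)$-bad and heavier than $\zeta$, or $P(\zeta)<4g2^{-L}P(\zeta+\eta')$. Such $\zeta$ have mass at most $2\cdot5^{-g}+4g2^{-L}$, and the second case does not involve $\eta$. Thus, except with probability $4\cdot3^b5^{-g}+4g3^{|B'|}2^{-L}\le2^{-L/2}$, the value $\zeta=E(x,0)$ satisfies
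\[
P(\zeta+\eta)\ge P(\zeta)/(4g),\qquad P(\zeta+\eta'+\eta)\le2^LP(\zeta)\qquad\text{for all }\eta,\eta'.
\]
Now $\mu[E]$ is the average of $P(\zeta+E(0,y-y'))$ over $y'$, and $y'$ agrees with $y$ on $B'$ with probability $2^{-|B'|}$. This gives (a) for $E$. Take a union bound over lists.

(b), (c) The expectation of $2^{-I(E;F\mid G)}$ is at most $1$. That of $2^{H(q'\mid q)}$ is at most $2N+1$, since the values of $q$ leave at most that many values for $q'$. Apply Markov's inequality and a union bound.

(d) Let $t_v=(\ell+11-\xi_v)W$, where the $\xi_v$ are independent and $\Pr[\xi_v\ge i]=2^{-i}$ for integers $i\ge0$. All thresholds are in range except with probability $2^{-11}$. Fix $x$ and a list $E$ of at most $h$ states. Given that $I(v;E)\ge t_v$, we have $I(v;E)>t_v+W$ with probability at least $1/4$, independently for different $v$. So the probability that more than $k$ states reach their thresholds and none exceeds it by more than $W$ is at most $(3/4)^k\le2^{-\ell(h+1)-10}$. Hence some choice of thresholds excludes this event for all $E$ on $99\%$ of the rows. Apply this to each prefix of the stack.

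(e) Start from the undiscarded rows that satisfy (a)--(d). While some class has a nonempty remainder that violates the bound, delete that remainder. Each class is deleted at most once. For fixed $E,J_1,\dots,J_j$ this removes measure at most $2^{-L}$, so the total is $o(1)$. \qed
\end{proof}

\subsection{The Simulation}

Let $v$ be a small state, and let $E,F$ be satisfiable lists of at most $h+1$ states. Write $\mu_E$ for $\mu$ conditioned on the equations of $E$. Give each point $p$ that satisfies $E$ the mass $\mu_E(p)\,\mu_F[v]/\mu_E[v]$. This measure has total mass at most $1$. Let $\nu$ be the sum of these measures over all $v,E,F$. Its total mass is at most $2^L$.

\begin{definition}[Configuration]
A configuration consists of a clean row $x$, a stack $E$ of length $j$ that is legal for $x$, and Bob's values $(E,J_j)(0,y)$. We require that $p=(x,y)$ satisfy the equations of $E$, and that
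\begin{equation}\label{e:typical}
\nu[J_i]\le2^{(8i+1)L}\mu[J_i\mid E_i]\qquad\text{for }0\le i\le j.
\end{equation}
\end{definition}
These requirements depend on $y$ only through the recorded values. The start state, with any of its clean rows, gives a configuration with $J_1=\emptyset$.

\begin{lemma}\label{l:protect}
In a configuration, let $v\in J_i$, and let $F$ be a list of at most $h+1$ states that is satisfied by $(x,y)$ for some $y$ with the recorded values. Then $I(v;F)\le I(v;E_i)+\Lambda-L$.
\end{lemma}
\begin{proof}
The summand of $\nu$ indexed by $v,E_i,F$ gives $\nu[J_i]\ge\mu[J_i\mid E_i]\,\mu[v\mid F]/\mu[v\mid E_i]$. By~\eqref{e:typical}, $\mu[v\mid F]\le2^{(8h+1)L}\mu[v\mid E_i]$. Apply Lemma~\ref{l:clean}(a) four times. \qed
\end{proof}

Consider a \texttt{Step} from the top state $q_j$ of a configuration to $q'$. Let $i$ be the least index with $I(q_i;q'\mid E_{i-1})\le W/2$, or $j+1$ if there is none. Put $E'=(E_{i-1},q')$. Thus Alice discards the oldest entry that shares little information with $q'$, along with all younger entries.

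\begin{lemma}\label{l:legal}
$E'$ is a stack that is legal for $x$.
\end{lemma}
\begin{proof}
By~\eqref{e:legal1}, $H(q_j)=I(q_j;E)\le(\ell+12)W$, so $H(q')\le D$ by Lemma~\ref{l:clean}(c). By part (a), every form of $q'$ takes some value with probability at least $2^{-D-L}$. Hence $q'$ is small. Also
\[
(i-1)W/2\le\sum_{l<i}I(q_l;q'\mid E_{l-1})=I(E_{i-1};q')\le D,
\]
so $i\le h$. The conditions at positions below $i$ are unchanged. For position $i$ we bound $I(v;E')$ according to the old value $\phi=\phi(v)$.
\begin{itemize}
\item If $\phi\le j$ and $\phi\ne i$, then Lemma~\ref{l:protect} and~\eqref{e:legal2} give $I(v;E')\le t_v+W/2+(h+2-\phi)\Lambda$. This implies~\eqref{e:legal1}. If $\phi>i$, it also implies~\eqref{e:legal2} at position $i$.
\item If $\phi=i$, then Lemma~\ref{l:clean}(b), the chain rule, and Lemma~\ref{l:protect} give
\[
I(v;q'\mid E_{i-1})\le I(q_i;q'\mid E_{i-1})+I(v;q'\mid E_i)+L\le W/2+\Lambda.
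\]
Since $I(v;E_{i-1})<t_v$, we obtain $I(v;E')\le t_v+W/2+\Lambda$.
\item If $\phi=\infty$, then Lemma~\ref{l:clean}(b) and (c) give
\[
I(v;E')\le I(v;E,q')+L\le I(v;E)+H(q'\mid E)+L\le t_v+3L.
\]
\end{itemize}
The last two bounds imply both~\eqref{e:legal1} and~\eqref{e:legal2}. \qed
\end{proof}

Let $J'$ be the set $J_i$ of the new stack. The earlier sets are unchanged.

\begin{lemma}\label{l:refresh}
Given Bob's values on $E'$ and $J'$, there is a row that forms a configuration with $E'$ and these values.
\end{lemma}
\begin{proof}
Draw $x'$ uniformly from the clean rows in the class of $x$ for $E'$, and keep $y$. The values of $E'$ and $J_{i-1}$ do not change. So only~\eqref{e:typical} at position $i$ needs proof. By Lemma~\ref{l:clean}(e) and (a), each value of $J'(x',y)$ has probability at most $2^{3L}\mu[J'\mid E',J_{i-1}]$. Summing over these values gives
\[
\E\,\frac{\nu[J']}{\mu[J'\mid E',J_{i-1}]}\le2^{3L}\nu[J_{i-1}].
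\]
Choose $x'$ for which the ratio is at most this bound. By Lemma~\ref{l:clean}(a) and (b), $\mu[J_{i-1}\mid E_{i-1}]\le2^{5L}\mu[J_{i-1}\mid E']$. Together with~\eqref{e:typical} at position $i-1$, this yields $\nu[J']\le2^{(8i+1)L}\mu[J'\mid E']$. \qed
\end{proof}

\begin{theorem}\label{t:dag}
Fix $\rho$, and let $\mathcal A$ be a set of pointer vectors that have equation programs. The problem of finding a falsified clause of the Tseitin formula, given $a\in\mathcal A$ and an admissible $y$, has a rectangle dag of size $2^{O(\ell^{13})}$.
\end{theorem}
\begin{proof}
The \emph{index} of a configuration consists of the rank of $q_j$, the forms of $E$ and $J_j$, and Bob's values on them. There are $O(\ell^4)$ forms, each with at most $(2N+1)^{D+L}$ values, so an index has $O(\ell^{13})$ bits. Associate a rectangle with each index. One side consists of the $a\in\mathcal A$ that have a configuration with this index. The other consists of the admissible $y$ with the stated values. The start index gives the whole domain.

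On each rectangle run the following protocol. Alice takes a configuration with that index. In the \texttt{Stop} case she names $O(1)$ vertices and the pointers of their edges, and Bob returns the selected bits. In the \texttt{Step} case she names $Z$ and $Z'$, and Bob sends $Z''(0,y)$. Alice now knows $q'$. She names the forms of $E'$ and $J'$, and Bob sends his values on them. By Lemmas~\ref{l:legal} and~\ref{l:refresh}, she can then announce an index of smaller rank whose rectangle contains $(a,y)$.

Each protocol exchanges $O(\ell^{13})$ bits. Join the protocol trees by linking each announcement to the rectangle of the announced index. The result is acyclic because ranks decrease. \qed
\end{proof}

\section{The Lower Bound}\label{sec:proof}

\begin{proof}[of Theorem~\ref{t:main}]
Perform the experiment of Section~\ref{sec:restrict}. By Theorem~\ref{t:test}, Markov's inequality, and Lemma~\ref{l:program}, an equation program exists with probability $1-o(1)$. With probability $1-o(1)$ we also have $|\Phi|\le n/100$, and $\rho$ leaves at least $m$ of Bob's positions unset in each table.

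By expansion, the components of $G_n-\Phi$ with at most $n/2$ vertices have total size at most $2|\Phi|$. So there is a component $G'$ with at least $0.98n$ vertices, and it contains $v^*$ with probability at least $0.98$. Every set containing between a third and two thirds of $G'$ has at least $0.32n-|\Phi|\ge0.3n$ boundary edges in $G'$.

Fix $v^*$, $z^*$, $\Phi$, $\rho$, and the pointers outside $G'$, so that these events hold and an equation program exists with conditional probability at least $1/2$. The pointers of $G'$ are then independent and uniform on the positions of $B$ left unset. By averaging, we can keep $m$ such positions in each table so that at least half of the remaining pointer vectors have equation programs. Set the selected bits outside $G'$ according to $z^*$, and set Bob's other unused free bits to zero.

What remains is the $m$-lifted search problem for a Tseitin formula on $G'$. Theorem~\ref{t:dag} solves it for half of the pointer vectors. A random cyclic shift of each table moves any given vector into this half with probability at least $1/2$. So some set of $O(n\log m)$ shifts suffices for all vectors, and Alice can announce which one to use. The whole problem therefore has a rectangle dag of size $2^{O(\ell^{13})}$, and $\ell^{13}=N^{26\varepsilon}=o(n)$. Facts~\ref{f:width} and~\ref{f:lift} require size $2^{\Omega(n)}$, a contradiction.

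Thus, for every constant $A$ and all sufficiently large $n$, there is no refutation of size at most $N^A$. The formulas $F_n$ do not depend on $A$. \qed
\end{proof}

\section{Related Work}\label{sec:related}

\paragraph{Branch-and-Cut:}
Pudl\'ak~\cite{pudlak} proved exponential lower bounds for cutting planes. Stabbing Planes~\cite{sp} models branching on general splits and is equivalent to tree-like Res(CP). Fleming et al.~\cite{fleming} proved lower bounds for it with bounded coefficients, and Gl\"aser and Pfetsch~\cite{gp} removed that restriction. These models do not allow the reuse of learned disjunctions.

\paragraph{Res(CP):}
Kraj\'{\i}\v{c}ek~\cite{kra98} obtained lower bounds when both the coefficients and the number of inequalities per line are restricted. The closest result to ours is due to Hirsch and Sluch~\cite{hs}. They prove exponential bounds without these restrictions, but for the system without the axioms $x\le1$. Their formulas become easy once those axioms are restored.

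\paragraph{SMT and Parities:}
Robere, Kolokolova and Ganesh~\cite{rkg} study proof systems for SMT solvers, with and without new atoms. Braun~\cite{braun} recently proved exponential bounds for dag-like resolution over parities, and Pang~\cite{pang} extended the method to polynomial equations over prime fields. Their arguments are algebraic, and we do not use them.

\paragraph{Techniques:}
Lemma~\ref{l:terms} follows~\cite{sbi} and Alekhnovich's use of locally consistent restrictions~\cite{alekhnovich}. Lemma~\ref{l:critical} uses the Fourier method of Esseen and Hal\'asz~\cite{halasz}. O'Donnell, Servedio and Tan~\cite{ost} proved a related anti-concentration theorem for polytopes. The sampling in Theorem~\ref{t:test} draws on Clarkson's algorithm~\cite{clarkson} and on inference dimension~\cite{klmz}. The random thresholds in Lemma~\ref{l:clean} come from low-diameter graph decompositions~\cite{ls,mpx}.

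\section{Conclusions and Future Work}\label{sec:concl}

We showed that general branching, cutting planes, and conflict learning together do not yield polynomial-size refutations of all infeasible $\{0,1\}$ programs. The bound holds for every search strategy and every precision of arithmetic.

Our bound is superpolynomial, and we have not proved an exponential one. The main loss occurs in Theorem~\ref{t:test}, where the parameters grow with each round and terms must have constant size. A second question concerns solvers that introduce new variables, including new theory terms. Our model allows arbitrary new inequalities over the input variables. Unrestricted definitions of new variables would give it the power of extended resolution.

\end{document}
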